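\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{thmIntro}{Theorem}
\renewcommand{\thethmIntro}{\Alph{thmIntro}}
\newtheorem{corIntro}[thmIntro]{Corollary}
\newtheorem{qstIntro}[thmIntro]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{pgr}[thm]{}
\newtheorem{exa}[thm]{Example}
\newtheorem{prbl}[thm]{Problem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\dn}{{\downarrow}}
\newcommand{\up}{{\uparrow}}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\rank}{rank}

\title[Layered graphs and the recognition problem]{Layered graphs and the recognition problem for purely infinite graph $C^*$-algebras}
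\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which purely infinite $C^*$-algebras are stably isomorphic to graph $C^*$-algebras. The answer consists of four conditions on ideals and $K$-theory, with no restriction on the size of the ideal lattice. As a consequence, phantom Cuntz--Krieger algebras do not exist, which answers a question of Arklint.

The proof passes from $C^*$-algebras to integer matrices that are triangular over a countable poset, and from these to graphs glued along that poset. The same route classifies all purely infinite graph $C^*$-algebras up to stable isomorphism, and solves the extension problem for those with finitely many ideals.
\end{abstract}

\maketitle

\section{Introduction}

Graph $C^*$-algebras are defined by generators and relations. It is therefore hard to tell whether an algebra obtained in another way, say as an extension or an inductive limit, is one of them. We call this the \emph{recognition problem}.

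\begin{qstIntro}\label{q:rec}
Which $C^*$-algebras are stably isomorphic to graph $C^*$-algebras?
\end{qstIntro}

Its best known special case concerns Cuntz--Krieger algebras. Following \cite{Ark}, a $C^*$-algebra \emph{looks like a Cuntz--Krieger algebra} if it is unital, separable, nuclear, purely infinite, of real rank zero and has finitely many ideals, and if each simple subquotient satisfies the UCT and has finitely generated $K$-groups of equal rank, with $K_1$ free. All purely infinite Cuntz--Krieger algebras have these properties. Any other algebra that has them is called a \emph{phantom} Cuntz--Krieger algebra.

\begin{qstIntro}[\cite{Ark}]\label{q:ph}
Do phantom Cuntz--Krieger algebras exist?
\end{qstIntro}

In this paper we answer Question~\ref{q:rec} for all purely infinite $C^*$-algebras, and we deduce that the answer to Question~\ref{q:ph} is no.

\subsection{Background}
For simple purely infinite algebras, both questions are settled by the Kirchberg--Phillips theorem and the range results of R{\o}rdam \cite{Ror} and Szyma\'nski \cite{Szy}. Beyond the simple case, recognition theorems are known for:
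\begin{itemize}
\item[(a)] algebras with one non-trivial ideal, where AF subquotients are also allowed \cite{EKTW,EGKRT};
\item[(b)] purely infinite algebras with certain finite primitive spectra, including accordion spaces \cite{ABK1};
\item[(c)] purely infinite algebras with finitely many ideals whose $K$-theoretic boundary maps all vanish \cite{Ben}.
\end{itemize}
More is known about comparing two algebras that are already given by graphs. Purely infinite Cuntz--Krieger algebras were classified in \cite{Res}, purely infinite graph algebras with finitely many ideals in \cite{BM}, and unital graph algebras in \cite{ERRS}. The range of reduced filtered $K$-theory on Cuntz--Krieger algebras was found in \cite{ABK2}. These results do not exclude phantoms: one also has to show that the layers of an abstract algebra are glued in a way that some graph can reproduce. As far as we know, Question~\ref{q:ph} has remained open.

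Our starting point is recent work of Ara, Bosa, Cantier, Pardo and Vilalta \cite{ABCPV} on the realization of refinement monoids. They encode a monoid as a diagram of abelian groups over a countable poset and place a Szyma\'nski graph at each regular point. These graphs are joined through auxiliary vertices, with the connecting edges spread over infinitely many vertices so that each emits only finitely many \cite[Section~4.2]{ABCPV}. They conclude that the regular graph monoids are the countable, primely generated, regular conical refinement monoids \cite[Section~7.2]{ABCPV}. For a purely infinite $C^*$-algebra, this prescribes the ideals and their $K_0$-groups. We apply the same scheme to a \emph{presentation} of the diagram, chosen so that it also records $K_1$ and all the gluing data.

\subsection{Main results and strategy}
Call an ideal \emph{local} if it is not the closed sum of the ideals strictly contained in it. Local ideals play the role of the primes in \cite{ABCPV}.

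\begin{thmIntro}\label{t:main}
A non-zero purely infinite $C^*$-algebra $A$ is stably isomorphic to a graph $C^*$-algebra if and only if the following conditions hold.
\begin{itemize}
\item[(G1)] $A$ is separable, nuclear and of real rank zero, and all its ideals satisfy the UCT.
\item[(G2)] Every ideal of $A$ is a closed sum of local ideals.
\item[(G3)] $K_1(A/J)$ is free for every ideal $J$.
\item[(G4)] For every $n\ge2$ and every family of ideals $(J_\lambda)$ with intersection $J$, the map $K_1(A/J;\Z/n)\to\prod_\lambda K_1(A/J_\lambda;\Z/n)$ is injective.
\end{itemize}
If the ideals of $A$ satisfy the descending chain condition, then {\rm(G2)} and {\rm(G4)} may be omitted.
\end{thmIntro}

Stabilizations of graph algebras are graph algebras \cite{Tom}, so a stable $A$ as above is itself a graph algebra. In general neither (G2) nor (G4) can be dropped; see Section~\ref{s:final}. For unital algebras we obtain isomorphisms.

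\begin{thmIntro}\label{t:fin}
Let $A$ be a unital, separable, nuclear, purely infinite $C^*$-algebra of real rank zero with finitely many ideals. Assume that its simple subquotients satisfy the UCT and have free $K_1$-groups.
\begin{itemize}
\item[(a)] $A$ is a graph $C^*$-algebra if and only if every simple subquotient $D$ has finitely generated $K$-groups with $\rank K_1(D)\le\rank K_0(D)$.
\item[(b)] $A$ is a Cuntz--Krieger algebra if and only if, in addition, all these inequalities are equalities.
\end{itemize}
In particular, phantom Cuntz--Krieger algebras do not exist.
\end{thmIntro}

\begin{corIntro}\label{c:ext}
Let $0\to B\to A\to D\to0$ be an extension, where $B$ and $D$ are purely infinite, are stably isomorphic to graph $C^*$-algebras, and satisfy the descending chain condition on ideals. Then $A$ is stably isomorphic to a graph $C^*$-algebra if and only if the exponential map $K_0(D)\to K_1(B)$ vanishes. If it vanishes, $A$ is unital, and $B$ and $D$ are stably isomorphic to Cuntz--Krieger algebras, then $A$ is a Cuntz--Krieger algebra.
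\end{corIntro}

The proofs have four steps:
\[
A\ \overset{(1)}{\longmapsto}\ I\text{-matrix }d\ \overset{(2)}{\longmapsto}\ \text{layered graph }E\ \overset{(3)}{\longmapsto}\ C^*(E),
\qquad A\otimes\cK\overset{(4)}{\cong}C^*(E)\otimes\cK .
\]

\noindent\textbf{Step (1).} Let $I$ be the poset of local ideals of $A$. We map a commutative algebra of ``vertices'' into $A\otimes\cK$, and show that the $K$-theory of the mapping cone is projective as a group filtered over $I$. This exhibits $A$, in ideal-related $KK$-theory, as the cone of an integer matrix $d$ (Section~\ref{s:1}). Two-term complexes of this kind appear in \cite{BM} for algebras that are given by graphs. Here they are extracted from an abstract algebra.

\smallskip\noindent\textbf{Step (2).} We glue strongly connected graphs along $I$, in the manner of \cite{ABCPV}, to obtain a graph $E$ whose matrix $d_E$ is stably equivalent to $d$ (Section~\ref{s:2}).

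\smallskip\noindent\textbf{Step (3).} We show that $C^*(E)$ is the cone of $d_E$ (Section~\ref{s:3}).

\smallskip\noindent\textbf{Step (4).} Kirchberg's classification theorem turns the resulting equivalence into an isomorphism (Section~\ref{s:4}). There we also classify purely infinite graph algebras with arbitrary ideal lattices (Theorem~\ref{t:class}).

\section{Preliminaries}

This section fixes notation and states the results that we take from the literature. Ideals are closed and two-sided, graphs are countable, and $\cK$ denotes the compact operators. We write DCC for the descending chain condition on ideals.

\subsection{Posets and matrices}
Let $I$ be a non-empty countable poset and $\cL(I)$ its lattice of lower subsets. Put
\[
\dn p=\{q\mid q\le p\},\qquad \up p=\{q\mid q\ge p\},\qquad L^p=I\setminus\up p .
\]
Thus $L^p$ is the largest lower subset not containing $p$, and $L=\bigcap_{p\notin L}L^p$ for all $L\in\cL(I)$.

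An \emph{$I$-set} is a countable set $S$ with a labelling $S\to I$, $s\mapsto|s|$. For $Y\subseteq I$ put $S_Y=\{s\mid |s|\in Y\}$, and put $S_p=S_{\{p\}}$. The $I$-set $\Omega=I\times\N$, labelled by its first coordinate, satisfies $S\sqcup\Omega\cong\Omega$ for every $S$.

A \emph{filtered group} is an abelian group $N$ with an increasing family of subgroups $N(L)$, $L\in\cL(I)$. Filtered homomorphisms are those that respect these subgroups. The \emph{free} filtered groups are the free abelian groups $\Z S$ on $I$-sets, with the subgroups $\Z S_L$.

\begin{dfn}
An \emph{$I$-matrix} is a filtered homomorphism $d\colon\Z S\to\Z T$. We write $d(s)=\sum_t d_{t,s}\,t$. Two $I$-matrices $d,d'$ are \emph{equivalent} if $d'=udv$ for filtered isomorphisms $u,v$. They are \emph{stably equivalent} if $d\oplus1_\Omega$ and $d'\oplus1_\Omega$ are equivalent.
\end{dfn}

For finite matrices, equivalences of this type were studied by Boyle and Huang \cite{BH}.

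\subsection{Algebras over a poset}
Let $X$ be the sober space whose lattice of open sets is $\cL(I)$. It is second countable, and each $p\in I$ gives a point of $X$ with smallest neighbourhood $\dn p$. An \emph{$I$-algebra} is a separable $C^*$-algebra $B$ over $X$ in the sense of \cite{MN}. That is, $B$ comes with a map $L\mapsto B(L)$ from $\cL(I)$ to its ideals that preserves arbitrary suprema and finite infima. We call $B$ \emph{continuous} if this map preserves all intersections, and \emph{tight} if it is a lattice isomorphism. For $Y=L'\setminus L$ with $L\subseteq L'$ in $\cL(I)$, put $B(Y)=B(L')/B(L)$.

For an $I$-set $S$, let $P_S$ be the continuous $I$-algebra $c_0(S)$ with $P_S(L)=c_0(S_L)$. We use the following facts on the ideal-related Kasparov category $KK(X)$.

\begin{thm}\label{t:kk}\leavevmode
\begin{itemize}
\item[(a)] \cite[Section~3]{MN} The category $KK(X)$ is triangulated, mapping cones of equivariant $*$-homomorphisms give exact triangles, and $B\cong B\otimes\cK$ in $KK(X)$. Evaluation on the classes $[\delta_s]$ gives an isomorphism
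\[
KK_*(X;P_S,B)\cong\prod_{s\in S}K_*(B(\dn|s|)).
\]
\item[(b)] \cite[Theorem~3.10]{DM}, \cite{Gab1} Let $B,D$ be nuclear continuous $I$-algebras. An element of $KK(X;B,D)$ is invertible if it induces a $KK$-equivalence $B(L)\to D(L)$ for every $L$.
\item[(c)] \cite{Kir,Gab2}, \cite[Theorem~9.1]{KR2} Two nuclear, stable, purely infinite, tight $I$-algebras of real rank zero that are isomorphic in $KK(X)$ are isomorphic as $C^*$-algebras.
\end{itemize}
\end{thm}

The formula in (a) is the adjunction \cite[Proposition~3.13]{MN} for each summand of $P_S$. It passes to the sum because cycles and homotopies can be made diagonal with respect to the projections $\delta_s$. Statement (b) is proved in \cite{DM} for $E$-theory over $X$, which agrees with $KK(X)$ on these algebras by \cite{Gab1}. The algebras in (c) are $\mathcal O_\infty$-stable by \cite{KR2}, so Kirchberg's theorem applies to them.

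By (a), the morphisms $P_S\to P_T$ in $KK(X)$ are precisely the $I$-matrices $\Z S\to\Z T$, composition is the matrix product, and $KK_1(X;P_S,P_T)=0$.

\begin{lma}\label{l:free}
Let $B$ be a nuclear continuous $I$-algebra such that each $B(L)$ satisfies the UCT and has $K_1(B(L))=0$. Let $\gamma_L\colon\Z S_L\to K_0(B(L))$ be isomorphisms, compatible with inclusions. Then some isomorphism $P_S\to B$ in $KK(X)$ induces all the $\gamma_L$.
\end{lma}
\begin{proof}
By Theorem~\ref{t:kk}(a), the elements $\gamma_{\dn|s|}(s)$ define a morphism $P_S\to B$. It induces $\gamma_L$ for every $L$, by compatibility. By the UCT, it is a $KK$-equivalence over each $L$, so Theorem~\ref{t:kk}(b) applies.
\end{proof}

\begin{dfn}
An $I$-matrix $d\colon\Z S\to\Z T$ \emph{presents} an $I$-algebra $B$ if $B$ is a cone of $d\colon P_S\to P_T$ in $KK(X)$.
\end{dfn}

\begin{lma}\label{l:cone}
Suppose that $d$ presents $B$ and $d'$ presents $B'$. Then $B\cong B'$ in $KK(X)$ if and only if $d$ and $d'$ are stably equivalent.
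\end{lma}
\begin{proof}
Isomorphic morphisms have isomorphic cones, and adding an identity morphism does not change the cone. This gives one implication.

For the other we may assume $B=B'$. Consider the exact triangles with maps $P_S\xrightarrow{d}P_T\xrightarrow{\pi}B$ and $P_{S'}\xrightarrow{d'}P_{T'}\xrightarrow{\pi'}B$. As $KK_1(X;P_{T'},P_S)$ and $KK_1(X;P_T,P_{S'})$ vanish, we have $\pi'=\pi a$ and $\pi=\pi'b$ for some $a,b$. Then
\[
(\pi,0)=(\pi,\pi')\begin{pmatrix}1&-a\\0&1\end{pmatrix},\qquad
(0,\pi')=(\pi,\pi')\begin{pmatrix}1&0\\-b&1\end{pmatrix}.
\]
So $(\pi,0)$ and $(0,\pi')$ differ by an automorphism of $P_T\oplus P_{T'}$. Their fibres $d\oplus1_{T'}$ and $1_T\oplus d'$ are therefore equivalent. Now add $1_\Omega$.
\end{proof}

\begin{pgr}[Mapping cones]\label{p:cone}
Let $B$ be a nuclear tight $I$-algebra whose ideals satisfy the UCT, and let $\pi\colon P_T\to B$ be an equivariant $*$-homomorphism. Its mapping cone $C$ is an $I$-algebra, with
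\[
C(L)=\{(a,f)\in P_T(L)\oplus C_0((0,1],B(L))\mid f(1)=\pi(a)\}.
\]
There are natural extensions
\begin{equation}\label{e:ext}
0\to C_0((0,1),B(Y))\to C(Y)\to P_T(Y)\to0 .
\end{equation}
It follows that $C$ is nuclear and continuous, and that each $C(L)$ satisfies the UCT. The maps $C\to P_T\to B$ are part of an exact triangle.
\end{pgr}

\subsection{Pure infiniteness and real rank zero}
Pure infiniteness passes to ideals, quotients, extensions and stably isomorphic algebras \cite[Section~4]{KR1}. Real rank zero passes to ideals, quotients and stably isomorphic algebras, and it implies that $K_0$ is generated by projections in the stabilization. An extension of two algebras of real rank zero has real rank zero if and only if its exponential map vanishes \cite[Section~3]{BP}. Thus, if $B$ has real rank zero and $J$ is an ideal, then $K_0(B)\to K_0(B/J)$ is surjective and
\begin{equation}\label{e:k1}
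0\to K_1(J)\to K_1(B)\to K_1(B/J)
\end{equation}
is exact.

We put $K_*(B;\Z/n)=K_*(B\otimes\mathcal O_{n+1})$. If $K_1(B)=0$ and $K_0(B)$ is free, then $K_1(B;\Z/n)=0$ and $K_0(B;\Z/n)=K_0(B)\otimes\Z/n$ naturally.

\subsection{Graph algebras}
A vertex of a graph $E$ is \emph{regular} if it emits a finite non-zero number of edges. The Toeplitz algebra $\cT(E)$ is universal for mutually orthogonal projections $q_v$ and partial isometries $t_e$ with mutually orthogonal ranges such that $t_e^*t_e=q_{r(e)}$ and $t_et_e^*\le q_{s(e)}$. Let $\cJ(E)$ be the ideal generated by the projections $g_v=q_v-\sum_{s(e)=v}t_et_e^*$, with $v$ regular. Then $C^*(E)=\cT(E)/\cJ(E)$, and we write $p_v$ for the image of $q_v$.

Let $H$ be a saturated hereditary set of vertices. We write $E_H$ and $E\setminus H$ for the full subgraphs on $H$ and on its complement, and $J_H$ for the ideal generated by $\{p_v\mid v\in H\}$. An infinite emitter is \emph{breaking} if, for some such $H$, a finite non-zero number of its edges end outside $H$.

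\begin{thm}\label{t:graph}
Let $E$ be a graph.
\begin{itemize}
\item[(a)] \cite{Pim,Kat} The inclusion $c_0(E^0)\to\cT(E)$ is an isomorphism on $K$-theory. Moreover $K_1(\cJ(E))=0$, and the classes $[g_v]$ form a basis of $K_0(\cJ(E))$. The algebra $C^*(E)$ is nuclear and satisfies the UCT.
\item[(b)] \cite{BHRS} If $E$ satisfies Condition~{\rm(K)} and has no breaking vertices, then $H\mapsto J_H$ is a lattice isomorphism onto the ideals of $C^*(E)$. Further, $C^*(E)/J_H=C^*(E\setminus H)$, and $C^*(E_H)$ is a full corner of $J_H$.
\item[(c)] \cite{HS} $C^*(E)$ is purely infinite if and only if every $p_v$ is properly infinite. In that case $C^*(E)$ has real rank zero, and $E$ satisfies Condition~{\rm(K)} and has no breaking vertices.
\item[(d)] \cite{DT} $C^*(E)$ is stably isomorphic to the algebra of a row-finite graph without sinks.
\item[(e)] \cite{AGR,AR} If $E^0$ is finite, every unital $C^*$-algebra stably isomorphic to $C^*(E)$ is a graph algebra. If $E$ is finite without sinks or sources, every such algebra is a Cuntz--Krieger algebra.
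\end{itemize}
\end{thm}

\section{From $C^*$-algebras to $I$-matrices}\label{s:1}

Here we carry out Step (1). Throughout the section, $A$ is a non-zero stable $C^*$-algebra that satisfies (G1) and (G3), together with \emph{either} (G2) and (G4), \emph{or} the DCC.

\subsection{The filtered group of relations}

\begin{lma}\label{l:poset}
The poset $I$ of local ideals of $A$ is countable. Letting $A(L)$ be the closed sum of the members of $L\in\cL(I)$ makes $A$ a tight $I$-algebra.
\end{lma}
\begin{proof}
The DCC implies (G2). Indeed, a minimal ideal violating (G2) would not be local, so it would be the closed sum of smaller ideals, and these satisfy (G2).

Intersection with an ideal distributes over closed sums. Hence a local ideal contained in a closed sum is contained in one of the summands, and the local ideals inside $A(L)$ are exactly the members of $L$. With (G2), this shows that $L\mapsto A(L)$ is a lattice isomorphism.

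Every ideal is generated by its projections, so a local ideal is generated by a single projection. By separability, there are only countably many projections up to equivalence.
\end{proof}

\begin{pgr}[Defining $N$]\label{p:N}
For each $p\in I$, choose a non-empty countable family $(e_t)_{t\in T_p}$ of projections in $A(\dn p)$ whose classes generate $K_0(A(\dn p))$. Take it finite whenever this group is finitely generated. These index sets form an $I$-set $T$. Since $A$ is stable, we may replace the $e_t$, $t\in T$, by equivalent projections that are mutually orthogonal. Then $\delta_t\mapsto e_t$ is an equivariant $*$-homomorphism $\pi\colon P_T\to A$. Let $C$ be its mapping cone, and put
\[
N=K_0(C),\qquad N(L)=K_0(C(L)).
\]
The elements of $N$ can be viewed as relations among the $e_t$, each with a chosen equivalence that implements it.
\end{pgr}

\begin{lma}\label{l:N}
For every difference $Y$ of lower subsets, $K_1(C(Y))=0$ and there is an exact sequence
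\begin{equation}\label{e:four}
0\to K_1(A(Y))\to K_0(C(Y))\to\Z T_Y\to K_0(A(Y))\to0 .
\end{equation}
The groups $N(L)$ embed in $N$, with $N(L')/N(L)=K_0(C(L'\setminus L))$ for $L\subseteq L'$. Moreover, for all $L,L'\in\cL(I)$:
\begin{itemize}
\item[(N1)] $N(L)=\sum_{p\in L}N(\dn p)$ and $N(L\cap L')=N(L)\cap N(L')$;
\item[(N2)] $N/N(L)$ is free;
\item[(N3)] $N(L)+nN=\bigcap_{p\notin L}\big(N(L^p)+nN\big)$ for all $n\ge0$.
\end{itemize}
\end{lma}
\begin{proof}
Let $B$ be an $I$-algebra such that $K_0(B(L'))\to K_0(B(L'\setminus L))$ is onto whenever $L\subseteq L'$. We first observe that
\begin{equation}\label{e:gen}
K_0(B(L))\text{ is generated by the images of the }K_0(B(\dn p)),\ p\in L .
\end{equation}
Indeed, $B(L_1\cup L_2)/B(L_2)\cong B(L_1)/B(L_1\cap L_2)$. So every class in $K_0(B(L_1\cup L_2))$ agrees with a class from $K_0(B(L_1))$ modulo the image of $K_0(B(L_2))$. This proves \eqref{e:gen} when $L$ is finitely generated, and continuity of $K_0$ gives the general case.

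By real rank zero, this applies to $A$. Hence $\Z T_Y\to K_0(A(Y))$ is onto for all $Y$. The six-term sequence of \eqref{e:ext} now gives \eqref{e:four} and $K_1(C(Y))=0$. Consequently, $K_0$ is exact on the extensions $0\to C(L)\to C(L')\to C(L'\setminus L)\to0$, and \eqref{e:gen} applies to $C$. This is the first half of (N1). The second half follows from $N(L)/N(L\cap L')\cong N(L\cup L')/N(L')$.

By \eqref{e:four}, the group $N/N(L)$ is an extension of a subgroup of $\Z T_{I\setminus L}$ by $K_1(A/A(L))$. Both are free, the latter by (G3). This proves (N2).

For (N3), we may assume $L\ne I$. The case $n=1$ is trivial. The case $n=0$ follows from the others, since no non-zero element of the free group $N/N(L)$ is divisible by all $n\ge2$. So let $n\ge2$.

Assume first that (G4) holds. For $Y=I\setminus L$, the extension \eqref{e:ext} gives an exact sequence, natural in $L$,
\[
0\to K_1(A/A(L);\Z/n)\to N/(N(L)+nN)\to\Z T_{I\setminus L}\otimes\Z/n .
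\]
Map it to the product of the corresponding sequences for $L^p$, $p\notin L$. The map on the left is injective by (G4). The map on the right is injective, because $t\in T_{I\setminus L}$ survives in the factor $p=|t|$. So the middle map is injective, which is (N3).

Assume now the DCC. Then $L$ is the intersection of finitely many $L^p$, so it is enough to show that $L\mapsto N(L)+nN$ preserves finite intersections. Let $y=a+nb=a'+nb'$ with $a\in N(L)$ and $a'\in N(L')$. Then $n(b'-b)=a-a'$ lies in $N(L\cup L')$. By (N1) and (N2), $b'-b=c-c'$ with $c\in N(L)$ and $c'\in N(L')$. Thus $a-nc=a'-nc'$ lies in $N(L\cap L')$, and $y=(a-nc)+n(b+c)$.
\end{proof}

\subsection{Projectivity}
If $I$ is finite, a filtered basis of $N$ can be built from the bottom up; see Proposition~\ref{p:fin}. In general $I$ may have no minimal elements, and we argue differently. We adapt the method of contents used in the projectivity criteria of Raynaud and Gruson \cite{RG}.

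\begin{prp}\label{p:proj}
Let $N=N(I)$ be a countable filtered group satisfying {\rm(N1)--(N3)}. Then $N\oplus\Z\Omega\cong\Z\Omega$ as filtered groups.
\end{prp}
\begin{proof}
Fix $y\in N$. For $p\in I$, let $c_p\ge0$ generate the ideal
\[
\{\varphi(y)\mid\varphi\colon N\to\Z\text{ additive},\ \varphi(N(L^p))=0\}.
\]
Since $N/N(L^p)$ is free, an integer $n\ge0$ divides $c_p$ if and only if $y\in N(L^p)+nN$. Note that $c_q$ divides $c_p$ whenever $q\le p$.

\smallskip\noindent\textbf{Claim 1.} \emph{The element $y$ belongs to $M=\sum_p c_pN(\dn p)$.}

\smallskip\noindent\emph{Proof of Claim 1.} The set $L_n=\{p\mid n\nmid c_p\}$ is a lower subset, and (N3) gives
\begin{equation}\label{e:Ln}
y\in N(L_n)+nN\qquad(n\ge0).
\end{equation}
It suffices to find, for each prime $\ell$, an integer $m$ prime to $\ell$ with $my\in M$. Put $\Lambda_k=L_{\ell^k}$. Then $\emptyset=\Lambda_0\subseteq\Lambda_1\subseteq\cdots$, with union $L_0$. By \eqref{e:Ln} for $n=0$ and (N1), $y\in N(\Lambda_r)$ for some $r$.

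We show by induction on $r$ that if $x\in N(\Lambda_r)$, and $x\in N(\Lambda_k)+\ell^kN$ for all $k<r$, then
\[
x\in\sum_{k<r}\ell^kN(\Lambda_{k+1}).
\]
For $r=0$ this holds because $N(\emptyset)=0$. For $r\ge1$, write $x=a+\ell^{r-1}b$ with $a\in N(\Lambda_{r-1})$. Then $\ell^{r-1}b\in N(\Lambda_r)$, so $b\in N(\Lambda_r)$ by (N2). The element $a$ satisfies the hypothesis for $r-1$, which completes the induction.

By \eqref{e:Ln}, this applies to $y$. Using (N1), we see that $y$ is a finite sum of elements $\ell^kz$ with $z\in N(\dn p)$ and $\ell^{k+1}\nmid c_p$. For each of them, $c_p$ divides $m\ell^k$ for some $m$ prime to $\ell$, so $m\ell^kz\in M$. The claim follows.

\smallskip\noindent\textbf{Claim 2.} \emph{Some filtered endomorphism of $N$ fixes $y$ and factors through a free filtered group.}

\smallskip\noindent\emph{Proof of Claim 2.} Write $y=\sum_{p\in F}c_pz_p$, with $F\subseteq I$ finite and $z_p\in N(\dn p)$. Choose $\varphi_p\colon N\to\Z$ vanishing on $N(L^p)$ with $\varphi_p(y)=c_p$. View $F$ as an $I$-set. The map $N\to\Z F$, $x\mapsto\sum_p\varphi_p(x)p$, is filtered, because $p\notin L$ implies $L\subseteq L^p$. The map $\Z F\to N$, $p\mapsto z_p$, is also filtered. Their composite fixes $y$, as claimed.

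\smallskip
Now enumerate $N=\{y_1,y_2,\dots\}$ and put $\rho_0=1$. Given $\rho_{k-1}$, use Claim~2 to choose filtered maps $\alpha_k\colon N\to\Z F_k$ and $\beta_k\colon\Z F_k\to N$ such that $\beta_k\alpha_k$ fixes $\rho_{k-1}(y_k)$. Put $\rho_k=(1-\beta_k\alpha_k)\rho_{k-1}$. Then $\rho_k(y_j)=0$ for $j\le k$, and
\[
1-\rho_k=\sum_{j\le k}\beta_j\alpha_j\rho_{j-1}.
\]
Hence $x\mapsto(\alpha_j\rho_{j-1}x)_j$ is a well-defined filtered map $N\to\bigoplus_j\Z F_j$, with filtered left inverse $\sum_j\beta_j$. So $\Z\Omega\cong N\oplus N'$ for some filtered group $N'$. Finally,
\[
\Z\Omega\cong\bigoplus_\N(N\oplus N')\cong N\oplus\bigoplus_\N(N'\oplus N)\cong N\oplus\Z\Omega.\qedhere
\]
\end{proof}

\begin{thm}\label{t:pres}
The $I$-algebra $A$ is presented by an $I$-matrix $\Z\Omega\to\Z\Omega$.
\end{thm}
\begin{proof}
By Paragraph~\ref{p:cone}, Lemma~\ref{l:N} and Proposition~\ref{p:proj}, we may apply Lemma~\ref{l:free} to $C\oplus P_\Omega$. So $C\oplus P_\Omega\cong P_\Omega$ in $KK(X)$. Now $A$ is the cone of $C\oplus P_\Omega\to P_T\oplus P_\Omega$, and $T\sqcup\Omega\cong\Omega$.
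\end{proof}

When $I$ is finite, the simple subquotients of $A$ are the algebras $A(\{p\})$, and we can control the size of the matrix.

\begin{prp}\label{p:fin}
Suppose that $I$ is finite and that each $K_*(A(\{p\}))$ is finitely generated. Then $A$ is presented by an $I$-matrix $\Z S\to\Z T$ such that $S$ and $T$ are finite, each $T_p$ is non-empty, and
\[
\#T_p-\#S_p=\rank K_0(A(\{p\}))-\rank K_1(A(\{p\}))\qquad(p\in I).
\]
\end{prp}
\begin{proof}
The groups $K_0(A(\dn p))$ are finitely generated, so the set $T$ of Paragraph~\ref{p:N} is finite. The group $K_0(C(\{p\}))=N(\dn p)/N(\dn p\setminus\{p\})$ is free by (N2), and has finite rank by \eqref{e:four}. Lift a basis of it to a subset $S_p$ of $N(\dn p)$. The displayed formula follows from \eqref{e:four}.

If $p$ is maximal in $L$, then $N(L)/N(L\setminus\{p\})\cong K_0(C(\{p\}))$. By induction on $\#L$, the map $\Z S_L\to N(L)$ is therefore bijective for all $L$. Lemma~\ref{l:free} gives $C\cong P_S$ in $KK(X)$.
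\end{proof}

\section{From $I$-matrices to graphs}\label{s:2}

This section contains Step (2). The graphs that we need are the following. The row-finite ones are super adaptable graphs without free primes, in the language of \cite{ABCPV}.

\begin{dfn}
A graph $E$ is \emph{layered over $I$} if it has a surjective labelling $E^0\to I$, $v\mapsto|v|$, such that:
\begin{itemize}
\item[(a)] there is a path from $v$ to $w$ if and only if $|w|\le|v|$;
\item[(b)] every vertex is the base of at least two loops;
\item[(c)] every infinite emitter is the base of infinitely many loops.
\end{itemize}
Let $R\subseteq E^0$ be the $I$-set of regular vertices. The \emph{matrix of $E$} is the $I$-matrix
\[
d_E\colon\Z R\to\Z E^0,\qquad d_E(v)=\sum_{s(e)=v}r(e)-v .
\]
\end{dfn}

\begin{pgr}[Defining $\cG(d)$]
Let $d\colon\Z S\to\Z T$ be an $I$-matrix of one of two kinds:
\begin{itemize}
\item[(i)] $S=T=\Omega$;
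\item[(ii)] $T$ is finite, each $T_p$ is non-empty, and $S$ is an $I$-subset of $T$.
\end{itemize}
We first choose an $I$-matrix $c\colon\Z T\to\Z T$ with non-negative entries, which will provide the connections. In case (ii), let $c_{t,s}=1$ if $|t|\le|s|$, and $c_{t,s}=0$ otherwise. In case (i), choose a sequence $(q_i)_{i\in\N}$ that exhausts $I$. Let $c(p,i)$ be the sum of the $(p,j)$ with $j\in\N\cap\{i-1,i,i+1\}$, plus $(q_i,1)$ if $q_i<p$. As in \cite{ABCPV}, the connections to the possibly infinitely many points below $p$ start at different vertices.

In both cases $c_{t,t}\ge1$. Further, if $|t|\le|s|$, there is a chain $s=s_0,\dots,s_k=t$ with all $c_{s_{j+1},s_j}>0$.

For $s\in S$ and $t\in T$, put $d^\pm_{t,s}=\max(\pm d_{t,s},0)+c_{t,s}$. These are $I$-matrices with non-negative entries, and $d=d^+-d^-$. The graph $\cG(d)$ has vertices $x_t$ and $y_t$ for $t\in T$, both labelled $|t|$. Its edges are as follows.
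\begin{itemize}
\item[(E1)] Each $y_t$ emits two loops and one edge to $x_t$.
\item[(E2)] For $s\in S$, the vertex $x_s$ emits one loop and, for each $t$, a further $d^+_{t,s}$ edges to $x_t$ and $d^-_{t,s}$ edges to $y_t$.
\item[(E3)] For $s\in T\setminus S$, the vertex $x_s$ emits infinitely many loops and, for each $t$, a further $c_{t,s}$ edges to each of $x_t$ and $y_t$.
\end{itemize}
By (E1), $y_t$ represents $-x_t$ in $K_0$. Removing negative entries in this way is a standard device in range results; compare \cite{Ror,Szy}.
\end{pgr}

\begin{thm}\label{t:G}
The graph $E=\cG(d)$ is layered over $I$, and $d_E$ is equivalent to $d\oplus1_T$. In case {\rm(i)}, $E$ is row-finite. In case {\rm(ii)}, $E^0$ is finite, and if $S=T$ then $E$ is finite without sinks or sources.
\end{thm}
\begin{proof}
No edge increases the label. Since $c_{t,t}\ge1$, there are edges in both directions between $x_t$ and $y_t$, and each $x_t$ has at least two loops. There is an edge from $x_s$ to $x_t$ whenever $c_{t,s}>0$. So $E$ is layered. Each column of $d$ and of $c$ has finite support, so the regular vertices are the $x_s$ with $s\in S$ and all the $y_t$. This gives the finiteness statements.

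Listing the $x$-vertices first, we have $d_E=\left(\begin{smallmatrix}d^+&1\\d^-&1\end{smallmatrix}\right)$, and
\[
\begin{pmatrix}1&-1\\0&1\end{pmatrix}
\begin{pmatrix}d^+&1\\d^-&1\end{pmatrix}
\begin{pmatrix}1&0\\-d^-&1\end{pmatrix}
=\begin{pmatrix}d&0\\0&1\end{pmatrix}.
\]
The outer factors and their inverses are $I$-matrices.
\end{proof}

\section{From graphs to $C^*$-algebras}\label{s:3}

We now prove Step (3). For finite $I$, a closely related statement is the computation of the obstruction class of a graph algebra in \cite{BM}.

\begin{thm}\label{t:E}
Let $E$ be layered over $I$. Then $C^*(E)$ is a nuclear, purely infinite, tight $I$-algebra of real rank zero, and it is presented by $d_E$.
\end{thm}
\begin{proof}
Two loops at $v$ make $p_v$ properly infinite. The hereditary sets are the sets $E^0_L$, $L\in\cL(I)$, and they are saturated because every vertex has a loop. By Theorem~\ref{t:graph}(a)--(c), $C^*(E)$ has the stated properties, with $C^*(E)(L)=J_{E^0_L}$, and its ideals satisfy the UCT.

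Let $C$ be the mapping cone of the equivariant $*$-homomorphism $P_{E^0}\to C^*(E)$, $\delta_v\mapsto p_v$. Fix $L$ and put $H=E^0_L$. There are $*$-homomorphisms
\begin{align*}
C(L)=\Cone\big(c_0(H)\to J_H\big)&\longleftarrow\Cone\big(c_0(H)\to C^*(E_H)\big)\\
&\longrightarrow\Cone\big(\cT(E_H)\to C^*(E_H)\big)\longleftarrow\cJ(E_H).
\end{align*}
The first two are isomorphisms on $K$-theory, by Theorem~\ref{t:graph}(a),(b) and the five lemma. The third is the map $a\mapsto(a,0)$, which is an isomorphism on $K$-theory by excision. A vertex of $H$ emits the same edges in $E_H$ as in $E$. So all four algebras are functorial in $L$, and the three maps are natural.

It follows that $K_1(C(L))=0$, and that $v\mapsto[g_v]$ defines isomorphisms $\gamma_L\colon\Z R_L\to K_0(C(L))$ compatible with inclusions. In $K_0(\cT(E_H))\cong\Z H$ we have
\[
[g_v]=[q_v]-\sum_{s(e)=v}[q_{r(e)}].
\]
Hence $C(L)\to c_0(H)$ sends $\gamma_L(v)$ to $-d_E(v)$. By Paragraph~\ref{p:cone} and Lemma~\ref{l:free}, there is an isomorphism $P_R\to C$ in $KK(X)$ whose composite with $C\to P_{E^0}$ is $-d_E$. So $-d_E$, and hence $d_E$, presents $C^*(E)$.
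\end{proof}

\section{Recognizing graph algebras}\label{s:4}

In this section we complete Step (4) and prove the results of the introduction.

\subsection{Necessity of the conditions}
The part of the next result that concerns (G2) is the ideal-theoretic form of the fact, proved in \cite[Section~7.2]{ABCPV}, that regular graph monoids are primely generated.

\begin{prp}\label{p:nec}
Every purely infinite graph $C^*$-algebra satisfies {\rm(G1)--(G4)}.
\end{prp}
\begin{proof}
The conditions are invariant under stable isomorphism. By Theorem~\ref{t:graph}(d), we may therefore consider $C^*(E)$ with $E$ row-finite and without sinks. Condition (G1) follows from Theorem~\ref{t:graph}(a)--(c).

For (G2), let $v$ lie on a cycle, and let $H_v$ be the set of vertices with no path to $v$. This set is hereditary. It is saturated, because every vertex outside it has a path of positive length to $v$. It contains every hereditary set that omits $v$. Thus every ideal not containing $p_v$ lies in $J_{H_v}$, while $p_v\notin J_{H_v}$. So the ideal generated by $p_v$ is local.

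Now let $H$ be saturated and hereditary. Let $H_0$ be the smallest saturated hereditary set containing all vertices of $H$ that lie on cycles. Then $J_H/J_{H_0}$ is Morita equivalent to the algebra of the acyclic graph $E_H\setminus H_0$, which is AF. Being purely infinite, it is zero. So $J_H=J_{H_0}$ is a closed sum of local ideals.

For (G3) and (G4), note that $E\setminus H$ has no sinks. By Theorem~\ref{t:graph}(a), the index maps of its Toeplitz extension give embeddings
\[
K_1(C^*(E)/J_H)\hookrightarrow\Z(E^0\setminus H),\qquad
K_1(C^*(E)/J_H;\Z/n)\hookrightarrow\Z(E^0\setminus H)\otimes\Z/n .
\]
The first proves (G3). For $H\subseteq H'$, the quotient map lifts to a $*$-homomorphism $\cT(E\setminus H)\to\cT(E\setminus H')$, which sends $g_v$ to $g_v$ if $v\notin H'$ and to $0$ otherwise. So the second embedding intertwines quotient maps with coordinate projections. If $H=\bigcap_\lambda H_\lambda$, every vertex outside $H$ lies outside some $H_\lambda$. This proves (G4).
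\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Necessity is Proposition~\ref{p:nec}. For the converse we may replace $A$ by $A\otimes\cK$, so that the assumptions of Section~\ref{s:1} hold. By Lemma~\ref{l:poset} and Theorem~\ref{t:pres}, $A$ is a tight $I$-algebra presented by some $d\colon\Z\Omega\to\Z\Omega$. Put $E=\cG(d)$. By Theorems~\ref{t:G} and \ref{t:E}, $C^*(E)$ is presented by a matrix stably equivalent to $d$. Lemma~\ref{l:cone} shows that $A\cong C^*(E)\otimes\cK$ in $KK(X)$. By Theorem~\ref{t:kk}(c), these $C^*$-algebras are isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fin}]
If $A=C^*(E)$, then $E^0$ is finite because $A$ is unital. By Theorem~\ref{t:graph}(b),(c), each simple subquotient is Morita equivalent to $C^*(F)$ for some $F=E_H\setminus H_0$. By Theorem~\ref{t:graph}(a), its $K$-groups are finitely generated, and $\rank K_0-\rank K_1$ is the number of non-regular vertices of $F$. This number is zero if $E$ is finite without sinks. So the conditions in (a) and (b) are necessary.

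Conversely, assume the condition in (a). By induction along a composition series, all ideals of $A$ satisfy the UCT and, by \eqref{e:k1}, all quotients have free $K_1$. Thus Proposition~\ref{p:fin} applies to $A\otimes\cK$. It gives a presenting matrix $d\colon\Z S\to\Z T$ with $\#S_p\le\#T_p$ for all $p$. We may therefore regard $S$ as an $I$-subset of $T$, with $S=T$ under the condition in (b). Put $E=\cG(d)$. As in the previous proof, $A\otimes\cK\cong C^*(E)\otimes\cK$. The result follows from Theorems~\ref{t:G} and \ref{t:graph}(e).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ext}]
The algebra $A$ is separable, nuclear and purely infinite, and it satisfies the DCC. If it is stably isomorphic to a graph algebra, then it has real rank zero, so the exponential map vanishes.

Conversely, if the map vanishes, then $A$ has real rank zero. Each ideal of $A$ is an extension of an ideal of $D$ by an ideal of $B$, so it satisfies the UCT. Each quotient of $A$ is an extension of a quotient of $D$ by a quotient of $B$, so its $K_1$-group is free by \eqref{e:k1}. Now apply Theorem~\ref{t:main}.

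In the Cuntz--Krieger case, $A$ has finitely many ideals, and its simple subquotients are those of $B$ and $D$. So Theorem~\ref{t:fin}(b) applies.
\end{proof}

\subsection{Classification}
The same steps give a complete invariant and its range, with no bound on the number of ideals.

\begin{thm}\label{t:class}\leavevmode
\begin{itemize}
\item[(a)] Every non-zero purely infinite graph $C^*$-algebra is stably isomorphic to the algebra of a row-finite layered graph.
\item[(b)] Let $E$ and $F$ be layered over $I$ and $I'$. Then $C^*(E)\otimes\cK\cong C^*(F)\otimes\cK$ if and only if there is an order isomorphism $I\cong I'$ under which $d_E$ and $d_F$ are stably equivalent.
\item[(c)] Every $I$-matrix is stably equivalent to $d_E$ for some row-finite layered graph $E$.
\end{itemize}
\end{thm}
\begin{proof}
Part (a) follows from Proposition~\ref{p:nec} and the proof of Theorem~\ref{t:main}. For (c), apply Theorem~\ref{t:G} to $d\oplus1_\Omega$.

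In (b), a stable isomorphism preserves local ideals, and these correspond to the sets $\dn p$. So it induces an order isomorphism $I\cong I'$ for which it is equivariant. Both implications now follow from Theorem~\ref{t:E}, Lemma~\ref{l:cone} and Theorem~\ref{t:kk}(c).
\end{proof}

\section{Final remarks and open questions}\label{s:final}

We first show that (G2) and (G4) are needed in Theorem~\ref{t:main}, and then list what our method leaves open.

\begin{exa}
Let $Z$ be the Cantor set. The purely infinite algebra $C(Z)\otimes\mathcal O_2$ has real rank zero, and all its ideals and quotients are $KK$-trivial. So it satisfies (G1), (G3) and (G4). It has no local ideals, so (G2) fails.
\end{exa}

\begin{exa}[A phantom with infinitely many ideals]
Let $I=\{p_1>p_2>\cdots\}$, and let $T=\{t_1,t_2,\dots\}$ with $|t_k|=p_k$. Define $d\colon\Z T\to\Z T$ by $d(t_k)=t_k-t_{k+1}$. By Theorems~\ref{t:class}(c) and \ref{t:E}, $d$ presents a purely infinite graph algebra $D$. Every non-zero ideal of $D$ has $K_0=\Z$ and $K_1=0$, and inclusions between non-zero ideals are isomorphisms on $K$-theory.

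Let $B$ be a UCT Kirchberg algebra with $K_0(B)=0$ and $K_1(B)=\Z$, and put $A=B\otimes D$. Then $A$ is purely infinite and has the same ideal lattice as $D$. By the K\"unneth formula, its non-zero ideals have $K_0=0$ and $K_1=\Z$, and $K_*(J'/J)=0$ whenever $0\ne J\subseteq J'$. A separable purely infinite algebra has real rank zero if its primitive spectrum has a basis of compact open sets and $K_0(J')\to K_0(J'/J)$ is always onto \cite[Theorem~4.2]{PR}. Hence $A$ satisfies (G1)--(G3), and all its simple subquotients are stably isomorphic to $\mathcal O_2$.

However, the non-zero ideals $J$ of $A$ have intersection $0$. We have $K_1(A/J;\Z/n)=0$ for all of them, while $K_1(A;\Z/n)=\Z/n$. So (G4) fails, and $A$ is not stably isomorphic to a graph algebra.
\end{exa}

We have not answered Question~\ref{q:rec} outside the purely infinite case. Step (1) does not use pure infiniteness. But AF subquotients carry an order that $I$-matrices do not record, and Theorem~\ref{t:kk}(c) does not apply to them.

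\begin{prbl}
Which $C^*$-algebras of real rank zero with finitely many ideals are stably isomorphic to graph $C^*$-algebras?
\end{prbl}

Our results decide isomorphism, rather than stable isomorphism, with a graph algebra when the algebra is stable, or unital with finitely many ideals.

\begin{prbl}
Which non-unital, non-stable purely infinite $C^*$-algebras satisfying (G1)--(G4) are themselves graph $C^*$-algebras?
\end{prbl}

\end{document}
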